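# LOCAL UNIFORMITY IN THE BOCHNER INEQUALITY AND IMPROVED SAMPLING FOR COLORINGS

Claude

*Autonomous unpublished manuscript*

We prove that the Glauber dynamics on $k$-colorings of a triangle-free graph with $n$ vertices and maximum degree $\Delta$ mixes in $O(n\log n)$ steps whenever $k\ge(1+\zeta)\Delta$ and $k$ exceeds a constant. All constants depend on $\zeta>0$ alone. Hayes and Vigoda obtained this bound for $k/\Delta>1.764$ and $\Delta=\Omega(\log n)$, and the ratio $1$ is best possible. Polynomial mixing persists down to $k=\Delta+O(\sqrt{\Delta\log\Delta})$.

For arbitrary graphs we prove $O(n\log n)$ mixing when $k\ge1.22\Delta$ and $k$ is large. The best previous ratio, with or without triangles, was $1+1/e=1.367\ldots$, with mixing time $O(n^2\log k)$.

**1. Introduction.** The Bochner method bounds the spectral gap of a reversible Markov chain by comparing the Laplacian of the chain with its square. It is classical in analysis [1], and has lately led to rapid progress on sampling colorings [7, 17, 22, 26]. We show how to feed into it a property of the stationary distribution, namely that a vertex usually has many more available colors than in the worst case. We also show how to turn the resulting gap into an optimal mixing time, uniformly in the degree.

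An *instance* is a graph $G=(V,E)$ with lists $L_v\subseteq[k]$. It has *slack* $\sigma$, an integer at least $2$, if $|L_v|\ge\deg(v)+\sigma$ for all $v$. Let $\Omega$ be the set of its proper list colorings and $\pi$ the uniform distribution on $\Omega$. We write $N(v)$ and $N[v]$ for open and closed neighborhoods, $A(X,v)=L_v\setminus X(N(v))$ for the available colors, and $X^{v\to c}$ for $X$ with $v$ recolored $c$. A *pinning* is the instance left after properly coloring some vertices, deleting them, and removing their colors from their neighbors' lists. It again has slack $\sigma$.

Let $\operatorname{Var}_Sf$ and $\operatorname{Ent}_Sf$ denote the expected variance and entropy of $f$ under $\pi$, conditioned on the colors outside $S$. The *Poincaré constant* and the *entropy constant* are the least $K$ for which, respectively,
$$\operatorname{Var}f\le K\sum_v\operatorname{Var}_vf\quad\text{for all }f,\qquad \operatorname{Ent}f\le K\sum_v\operatorname{Ent}_vf\quad\text{for all }f\ge0.$$
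Define the Laplacian on $L^2(\pi)$ by
$$(\mathcal Lf)(X)=\sum_v\sum_{c\in A(X,v)}\bigl(f(X)-f(X^{v\to c})\bigr).$$

THEOREM 1.1 (cf. [1]). *If $\kappa>0$ and $\|\mathcal Lf\|^2\ge\kappa\langle f,\mathcal Lf\rangle$ for all $f$, then the Poincaré constant is at most $k/\kappa$.*

Indeed, with slack $2$ single recolorings connect $\Omega$, so $\mathcal L$ has spectral gap at least $\kappa$. Moreover $\langle f,\mathcal Lf\rangle\le k\sum_v\operatorname{Var}_vf$.

Yang [26] discovered that an inequality of this kind can be derived from hard-core models hidden in the color classes. The *hard-core model* with fugacities $z=(z_v)$ gives an independent set $I$ probability proportional to $\prod_{v\in I}z_v$. Let $\Gamma(G,\lambda)$ be the least constant such that
$$\operatorname{Var}F\le\Gamma(G,\lambda)\,\mathbf E\sum_{v\in I}\bigl(F(I)-F(I-v)\bigr)^2$$
for all functions $F$ and all fugacities $0\le z_v\le\lambda_v$. In [26] the fugacity is bounded by the reciprocal of the *minimum* number of available colors. Our first theorem allows the *expected* number instead. A *neighborhood instance at $v$* is any instance of slack $\sigma-1$ on the graph $G[N(v)]$.

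THEOREM 1.2. *For every $K\ge1$ there is $C$ with the following property. Consider an instance of slack $\sigma$ with $\sigma^2\ge Ck\ln k$. Let $\ell_v\in[k/K,k]$ be numbers such that $\Gamma=\Gamma(G,(1/\ell_v)_v)\le k/C$. Suppose that each vertex $v$ satisfies one of the following.*

(i) $\ell_v\le\sigma-1$.

(ii) *Every neighborhood instance at $v$ has entropy constant at most $K$, and its uniformly random coloring $\xi$ satisfies $\mathbf E|L_v\setminus\xi(N(v))|\ge\ell_v+\sigma/K$.*

*Then the Poincaré constant is at most $4K\Gamma$.*

Our second theorem passes from variance to entropy. Chen, Liu and Vigoda [12] have a result of this type whose constant depends on the degree and on $k$. Ours depends on neither.

THEOREM 1.3. *For every $K\ge1$ there is $C$ with the following property. If an instance has slack at least $k/K$, and it and all its pinnings have Poincaré constant at most $K$, then its entropy constant is at most $C$.*

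Both theorems are proved in Section 3.

1.1. *Results for colorings.* Let $G$ have $n$ vertices and maximum degree at most $\Delta$, and let every list be $[k]$. A step of the heat-bath *Glauber dynamics* $(X_t)$ picks a uniformly random vertex $v$ and gives it a uniformly random color from $A(X_t,v)$.

THEOREM 1.4. *For every $\zeta>0$ there is $C$ with the following property. Let $k\ge\max\{(1+\zeta)\Delta,C\}$. Suppose that $G$ is triangle-free or, more generally, that each vertex lies in at most $(k-\Delta)^2$ triangles. Then for every $X_0\in[k]^V$, every $0<\delta<1$ and every $T\ge Cn\ln(2n/\delta)$,*
$$\|X_T-\pi\|_{\rm TV}\le\delta.$$

THEOREM 1.5. *There is an absolute constant $C$ such that the conclusion of Theorem 1.4 holds for every graph when $k\ge\max\{1.22\Delta,C\}$.*

THEOREM 1.6. *There is an absolute constant $C$ with the following property. If $G$ is triangle-free, $\Delta\ge2$ and $k\ge\Delta+C\sqrt{\Delta\ln\Delta}$, then the Glauber dynamics on $\Omega$ has spectral gap at least $(k-\Delta)^2/(Ck^2n)$. Its mixing time is therefore $O(k^2(k-\Delta)^{-2}n^2\log k)$.*

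The ratio $1$ in Theorems 1.4 and 1.6 cannot be improved. For $k=\Delta+1$, take $K_{k,k}$ minus a perfect matching and give both ends of the $i$th missing edge color $i$. The dynamics never leaves this coloring.

Hayes and Vigoda [19] proved $O(n\log n)$ mixing on triangle-free graphs for $k/\Delta>1.764$ and $\Delta=\Omega(\log n)$. Polynomial mixing at that ratio was later shown for all degrees [9, 16], as was an optimal spectral gap [5]. Ratios near $1$ were reached under stronger girth assumptions by Hayes and Vigoda [18], by Jain, Mizgerd and Vigoda [20], and at girth $5$ by Chen and Liu [7], who identify $4$-cycles as the obstacle to the triangle-free case. A constant number of colors beyond $\Delta$ suffices when the girth is large in terms of $\Delta$ [11], and on line graphs [17].

For general graphs, Jerrum's ratio $2$ [21] was lowered to $11/6$ [24] and, for large $\Delta$, to $1.809$ [3], $1.7408$ [22] and $1+1/e$ [26]. The last result, due to Yang, was also the best known for triangle-free graphs. It gives mixing time $O(n^2\log k)$ when the degree is unbounded.

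Rapid mixing is conjectured for all graphs when $k\ge\Delta+2$. We do not prove this conjecture, and ratios between $1$ and $1.22$ remain open for general graphs.

1.2. *Results for independent sets.* The applications need two statements about the hard-core model. The first bounds $\Gamma$.

THEOREM 1.7. *Let $K,\varepsilon>0$, let $G$ have maximum degree at most $\Delta$, and let $\lambda_v\le K/\Delta$ for all $v$. Then $\Gamma(G,\lambda)$ is bounded in terms of $K$ and $\varepsilon$ in each of the following cases.*

(a) $|V|\le\Delta$.

(b) $\lambda_v\deg(v)\le(1-\varepsilon)e$ *for all $v$.*

(c) *There is an integer $\omega\ge\varepsilon\Delta$ such that, for all $v$ and all $U\subseteq N(v)$,*
$$\lambda_v\,(\omega+|U|)\exp\Bigl(-\sum_{u\in U}\frac1{\omega+|N(u)\setminus N[v]|}\Bigr)<1.$$

(d) $\lambda_v\le e^{1-\varepsilon}/\Delta$ *for all $v$. In this case $\Gamma(G,\lambda)\le e^3(1+1/\varepsilon)^2$.*

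Cases (b) and (d) are variants of known bounds in the uniqueness regime [4, 6, 10, 25], and we include short proofs. The new case is (c), which permits fugacities above $e/\Delta$ at vertices lying in many triangles.

The second statement compares the partition function with the marginals, in the spirit of the occupancy method [13, 27]. Put
$$\psi(y)=\frac{(1+y)\ln(1+y)}y=\int_0^1\frac{1+y}{1+ry}\,dr.$$
The integral shows that $\psi$ is increasing and concave, with $1\le\psi(y)\le1+y/2$.

THEOREM 1.8. *In every hard-core model, the partition function $Z=\sum_I\prod_{u\in I}z_u$ satisfies*
$$\ln Z\le\sum_u\mathbf{Pr}(u\in I)\,\psi\bigl(z_u(\deg(u)+1)\bigr).$$

These two theorems are proved in Section 4, independently of the rest of the paper.

**2. Sampling colorings.**

2.1. *Local uniformity.* We begin with Yang's construction [26], modified so that the fugacities never exceed prescribed values.

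Fix an instance, a color $c$ and numbers $\ell_v>0$. For $X\in\Omega$ put
$$z_v(X)=\frac1{\max\{|A(X,v)\setminus\{c\}|,\ \ell_v\}}.$$
To *hide* $c$, draw $X$ from $\pi$ and form $Y$ as follows. Independently, each vertex $v$ of color $c$ receives each color of $A(X,v)\setminus\{c\}$ with probability $z_v(X)$, and keeps $c$ with the remaining probability. Let $I$ be the set of vertices that changed color.

LEMMA 2.1. *Given $Y$, the set $I$ follows the hard-core model with fugacities $z_v(Y)$ on the subgraph induced by $H_Y=\{v:Y(v)\ne c,\ c\in A(Y,v)\}$.*

PROOF. A vertex $v$ with $X(v)=c$ has no neighbor in $I$, so $A(X,v)=A(Y,v)$. Hence $I$ is an independent subset of $H_Y$. Conversely, each such subset determines a proper coloring $X$ from which $Y$ can be reached. The probability of the pair $(Y,I)$ is
$$\frac1{|\Omega|}\prod_{v\in I}z_v(Y)\prod_{v:Y(v)=c}\bigl(1-|A(Y,v)\setminus\{c\}|\,z_v(Y)\bigr),$$
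and the last product does not depend on $I$. □

The next lemma extends the bound on available colors used in [15, 19] to neighborhoods that contain edges.

LEMMA 2.2. *Let $v$ be a vertex in an instance of slack $\sigma\ge3$, and let $\xi$ be a uniformly random coloring of a neighborhood instance at $v$. For $u\in N(v)$ put $y_u=(|N(u)\cap N(v)|+1)/(\sigma-2)$. Then for every $U\subseteq N(v)$, with $b=|L_v|-|N(v)\setminus U|\ge\sigma+|U|$,*
$$\mathbf E|L_v\setminus\xi(N(v))|\ge b\exp\Bigl(-\frac1b\sum_{u\in U}\psi(y_u)\Bigr).$$

PROOF. Condition on $\xi$ outside $U$. This leaves an instance of slack $\sigma-1$ on $G[U]$, and we can choose a set $R\subseteq L_v$ of $b$ colors not yet used.

For $c\in R$, hide $c$ in this instance with all $\ell_u=1$. Then $I$ is the entire color class of $c$, and the fugacities are at most $1/(\sigma-2)$. Let $Z_Y$ be the partition function of the hidden model. Jensen's inequality and Theorem 1.8 give
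$$\mathbf{Pr}(c\notin\xi(U))=\mathbf E\,Z_Y^{-1}\ge\exp\Bigl(-\sum_{u\in U}\psi(y_u)\mathbf{Pr}(\xi(u)=c)\Bigr).$$
Now sum over $c\in R$, using the convexity of the exponential and $\sum_c\mathbf{Pr}(\xi(u)=c)\le1$. □

COROLLARY 2.3. *If moreover $\sigma\ge10$, $\sigma^2\ge4k$ and $v$ lies in at most $\sigma^2$ triangles, then*
$$\mathbf E|L_v\setminus\xi(N(v))|\ge(|L_v|-\sigma/2)/e.$$

PROOF. Take $U=N(v)$, so that $b=|L_v|$. Then
$$\sum_u\psi(y_u)\le\deg(v)+\frac{2\sigma^2+k}{2(\sigma-2)}\le\deg(v)+\frac{3\sigma}2\le b+\frac\sigma2,$$
and $be^{-1-\sigma/(2b)}\ge(b-\sigma/2)/e$. □

2.2. *Graphs with few triangles.* We first check the entropy hypothesis in Theorem 1.2(ii), and record how mixing times follow.

LEMMA 2.4. *For every $K\ge1$ there is $C$ such that, if $k\ge C$, every instance with at most $k$ vertices and slack $\sigma\ge k/K$ has entropy constant at most $C$.*

PROOF. Take $\ell_v=\sigma-1\ge k/(2K)$. Theorem 1.7(a), with $k$ as the degree bound, bounds $\Gamma$ in terms of $K$. Theorem 1.2, with alternative (i), then bounds the Poincaré constant. The same argument applies to every pinning, so Theorem 1.3 completes the proof. □

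LEMMA 2.5. *Suppose that all lists equal $[k]$ and that the hypotheses of Theorem 1.3 hold. Then the conclusion of Theorem 1.4 holds, with $C$ depending only on $K$.*

PROOF. If $k>3n$, then $k$ is more than three times the maximum degree, and Jerrum's coupling [21] gives the result. So assume $k\le3n$.

The coloring is proper once every vertex has been updated. This happens within $\lceil n\ln(2n/\delta)\rceil$ steps, except with probability $\delta/2$. Let $C_0$ be the constant from Theorem 1.3, and let $P$ be the transition operator on $\Omega$. By convexity of entropy,
$$\operatorname{Ent}(Pf)\le\operatorname{Ent}f-\frac1n\sum_v\operatorname{Ent}_vf\le\Bigl(1-\frac1{C_0n}\Bigr)\operatorname{Ent}f.$$
Thus, $t$ steps after a proper start, the relative entropy with respect to $\pi$ is at most $e^{-t/(C_0n)}n\ln(3n)$. Pinsker's inequality gives the claim. □

PROOF OF THEOREM 1.4. Put $\sigma=k-\Delta\ge\zeta k/(1+\zeta)$ and consider any pinning, possibly the empty one. In it, set
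$$\ell_v=\frac{|L_v|-3\sigma/4}e\ge\frac{\deg(v)+\sigma/4}e.\tag{1}$$
For large $k$, Corollary 2.3 and Lemma 2.4 give condition (ii) of Theorem 1.2, with $K$ depending only on $\zeta$.

Also $\deg(v)/\ell_v\le(1-\sigma/(4k))e$ and $1/\ell_v\le4e/\sigma$. So Theorem 1.7(b), with degree bound $k$, bounds $\Gamma$ in terms of $\zeta$. By Theorem 1.2, all pinnings have bounded Poincaré constant, and Lemma 2.5 applies. □

PROOF OF THEOREM 1.6. Put $\sigma=k-\Delta$. By taking $C$ large we can make $\sigma^2/(k\ln k)$ as large as we wish. Use (1) in the unpinned instance, so that $\ell_v=(\Delta+\sigma/4)/e\ge k/11$.

Neighborhood instances have no edges. Their distributions are therefore product measures, with entropy constant at most $1$. By Corollary 2.3, condition (ii) holds with $K=11$.

Theorem 1.7(d) applies with $\varepsilon=\sigma/(4k)$ and gives $\Gamma\le25e^3k^2/\sigma^2$, which is an arbitrarily small multiple of $k$. By Theorem 1.2 the Poincaré constant is $O(k^2/\sigma^2)$. The spectral gap is the reciprocal of $n$ times this constant, and the mixing bound follows from $|\Omega|\le k^n$. □

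2.3. *Arbitrary graphs.* Triangles at $v$ weaken Lemma 2.2, but they also relax the condition in Theorem 1.7(c). The following inequality weighs one effect against the other.

OBSERVATION 2.6. *For $\mu>0$ and $0<y<4.6$,*
$$\frac{\psi(y)}{1+\mu}\le\frac1{4.6-y}+\frac1{\mu(\mu+1/2)}.$$

PROOF. The inequality $\frac{1+\mu}{\mu(\mu+1/2)}\ge\frac{1.36}\mu-0.08$ reduces to $(\mu-2)^2\ge0$. Hence, with $x=4.6-y$,
$$\frac{1+\mu}x+\frac{1+\mu}{\mu(\mu+1/2)}\ge\frac1x+2\sqrt{\frac{1.36}x}-0.08.$$
The right side is convex in $y$. Its tangent at $y=1.2$ has intercept $1.1520\ldots$ and slope $0.2725\ldots$. The tangent to the concave function $\psi$ at $y=1.35$ has the smaller intercept $1.1202\ldots$ and the smaller slope $0.2719\ldots$. □

PROOF OF THEOREM 1.5. We have $(1+\mu)e^{-1/(\mu+1/2)}>\mu$ for all $\mu\ge0$, because $\ln(1+1/\mu)>1/(\mu+1/2)$ for $\mu>0$. By compactness there is an absolute constant $0<w\le0.05$ such that
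$$(1+\mu)e^{-1/(\mu+1/2)}\ge(1+w)^2(\mu+w)\qquad(0\le\mu\le5).\tag{2}$$
Put $\sigma=k-\Delta\ge k/6$, $\rho=\sigma-2$ and $\omega=\lfloor w\rho\rfloor$. For large $k$ we have $\Delta\le4.55\rho$.

Consider a vertex $v$ of any pinning. Let $\bar m_v\in[\sigma,k]$ be the minimum of $\mathbf E|L_v\setminus\xi(N(v))|$ over the neighborhood instances at $v$. For $u\in N(v)$,
$$d_u:=\omega+|N(u)\setminus N[v]|\le\omega+\Delta-\rho y_u\le\rho(4.6-y_u).$$
Let $U\subseteq N(v)$ and $\mu=|U|/\rho$. The bound in Lemma 2.2 increases with $b$, and $b\ge\rho(1+\mu)$. By Observation 2.6 and (2),
$$\bar m_v\ge\rho(1+\mu)e^{-1/(\mu+1/2)}\exp\Bigl(-\sum_{u\in U}\frac1{d_u}\Bigr)\ge(1+w)^2(\omega+|U|)\exp\Bigl(-\sum_{u\in U}\frac1{d_u}\Bigr).$$
For empty $U$, the first inequality follows directly from $\bar m_v\ge\sigma$.

Take $\ell_v=\bar m_v/(1+w)$. Then the fugacities $1/\ell_v$ satisfy Theorem 1.7(c) with degree bound $k$, so $\Gamma$ is at most an absolute constant. Since $\bar m_v\ge\ell_v+w\sigma/2$, Lemma 2.4 shows that condition (ii) of Theorem 1.2 holds with an absolute $K$. Hence all pinnings have bounded Poincaré constant, and Lemma 2.5 applies. □

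**3. Variance and entropy.** This section proves Theorems 1.2 and 1.3.

3.1. *From local uniformity to a spectral gap.* Fix an instance of slack $\sigma\ge4$ and a function $f$. Write $m_v=|A(X,v)|$, and let $P_v$ be conditional expectation given the colors off $v$. Put
$$a_v(c)=f(X^{v\to c})-P_vf(X)\quad\text{for }c\in A(X,v),$$
and $a_v(c)=0$ for other $c$. Let $\gamma_v=\sum_ca_v(c)^2$. None of these quantities depends on $X(v)$. Define
$$Q_{v,c}f=(m_v\mathbf 1_{X(v)=c}-1)\,a_v(c),\qquad Q_c=\sum_vQ_{v,c},\qquad\mathcal L_v=\sum_cQ_{v,c}.$$
Up to scaling, the $Q_{v,c}$ are the projections of Li and Oveis Gharan [22]. They are self-adjoint, with $\langle f,Q_{v,c}f\rangle=\mathbf E\,a_v(c)^2\ge0$. We have $\mathcal L_vf=m_v(f-P_vf)$, so $\mathcal L=\sum_v\mathcal L_v=\sum_cQ_c$ and
$$\mathcal E:=\langle f,\mathcal Lf\rangle=\sum_v\mathbf E\gamma_v=\frac12\sum_v\mathbf E\sum_{c\in A(X,v)}\bigl(f(X)-f(X^{v\to c})\bigr)^2.\tag{3}$$

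For an edge $uv$, display only the colors $x=X(u)$ and $y=X(v)$, and put
$$\mathcal R_{uv}=\mathbf E\sum_{x',y'}\bigl(f(x,y)-f(x',y)-f(x,y')+f(x',y')\bigr)^2,$$
where the sum is over those $x',y'$ for which all four colorings lie in $\Omega$.

Comparisons like the next one appear in [22, 26], and the decomposition in its proof follows [22]. We need two refinements. We keep the terms $\mathcal R_{uv}$, and we express the error at $v$ through $m_v$ rather than $\sigma$.

LEMMA 3.1. *There is an absolute constant $C_1$ such that*
$$\|\mathcal Lf\|^2\ge\sum_c\|Q_cf\|^2+\frac1{48}\sum_v\sum_{u\in N(v)}\mathcal R_{uv}-C_1k^2\sum_v\mathbf E\frac{\gamma_v}{m_v^2}.$$

PROOF. For each ordered pair $u,v$ we compare $\langle\mathcal L_uf,\mathcal L_vf\rangle$ with $\sum_c\langle Q_{u,c}f,Q_{v,c}f\rangle$. If $u=v$, these are $\mathbf E\,m_v\gamma_v$ and $\mathbf E(m_v-1)\gamma_v$. If $u,v$ are distinct and nonadjacent, then $Q_{u,c}$ and $Q_{v,c'}$ are commuting positive semidefinite operators. In both cases the first quantity is at least the second.

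Let $uv$ be an edge, and fix all other colors. This leaves lists $A$ at $u$ and $B$ at $v$, of sizes $\alpha,\beta\in[5,k]$. We use counting measure on $\{(x,y)\in A\times B:x\ne y\}$, with norm $|\cdot|$. Projecting onto additive functions, write
$$f=\text{const}+g(x)+h(y)+r(x,y),$$
where $\sum_Ag=\sum_Bh=0$ and all row and column sums of $r$ vanish. Extend $g,h$ by zero to vectors in $\mathbb R^k$, whose Euclidean norms we also write $|g|,|h|$.

Here $m_u=\alpha-\mathbf 1_A(y)$ and $m_v=\beta-\mathbf 1_B(x)$. The functions $a=f-P_uf$ and $b=f-P_vf$ are
$$a=g(x)+g(y)/m_u+r,\qquad b=h(y)+h(x)/m_v+r.$$
Since $r$ is orthogonal to additive functions,
$$|a|^2\ge\sum_{y\in B}\bigl(|g|^2-(1+1/m_u)g(y)^2\bigr)\ge\frac\beta2|g|^2,\qquad\text{and likewise}\quad|b|^2\ge\frac\alpha2|h|^2.\tag{4}$$

The first quantity to be compared is $S_1=\sum(\tilde g+m_ur)(\tilde h+m_vr)$, where $\tilde g=m_ug(x)+g(y)$ and $\tilde h=m_vh(y)+h(x)$. Put $\theta=(\sum_{A\cap B}g)(\sum_{A\cap B}h)$, so that $|\theta|\le k|g||h|$. Then
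$$\sum m_um_vg(x)h(y)=\theta-(\alpha-1)(\beta-1)\,g\cdot h,\qquad\sum g(y)h(x)=\theta-g\cdot h.$$
Each of $\sum m_ug(x)h(x)$ and $\sum m_vg(y)h(y)$ equals $\alpha\beta\,g\cdot h+O(k|g||h|)$. Hence
$$\sum\tilde g\tilde h=\alpha\beta\,g\cdot h+O(k|g||h|).$$
The function $m_v\tilde g$ differs from an additive function by $\mathbf 1_A(y)m_vg(x)+\mathbf 1_B(x)g(y)$, whose norm is at most $2\beta\sqrt\alpha|g|$. Therefore
$$\Bigl|\sum m_v\tilde gr\Bigr|\le\frac{\alpha\beta}8|r|^2+8\beta|g|^2,$$
and symmetrically for $\sum m_u\tilde hr$. Using $m_um_v\ge\frac{16}{25}\alpha\beta$ and (4), we get
$$S_1\ge\alpha\beta\,g\cdot h+\frac{\alpha\beta}3|r|^2-O\bigl(k|g||h|+|a|^2+|b|^2\bigr).$$

In the second quantity, only colors $c\in(A\cap B)\setminus\{x,y\}$ contribute. It equals
$$S_2=\sum_{c\in A\cap B}\Bigl(\sum_{y\in B-c}a(c,y)\Bigr)\Bigl(\sum_{x\in A-c}b(x,c)\Bigr)-\sum_{\substack{c,x\in A\cap B\\c\ne x}}a(c,x)b(x,c).$$
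For $c\in A\cap B$,
$$\sum_{y\in B-c}a(c,y)=(\beta-1)g(c)+\frac1{\alpha-1}\sum_{y\in(A\cap B)-c}g(y).$$
As a vector indexed by $A\cap B$, this is within $2|g|$ of $\beta g$. The same holds for $b$ and $\alpha h$. Thus $S_2=\alpha\beta\,g\cdot h+O(k|g||h|+|a||b|)$.

By (4), $|g||h|\le|a|^2/\alpha+|b|^2/\beta$. Hence
$$S_1-S_2\ge\frac{\alpha\beta}3|r|^2-O(k)\Bigl(\frac{|a|^2}\alpha+\frac{|b|^2}\beta\Bigr).$$
The alternating sums in $\mathcal R_{uv}$ involve only $r$, so their squares total at most $16\alpha\beta|r|^2$. Finally, $\alpha\ge m_u$ and $\mathbf E(a^2/m_u)=\mathbf E(\gamma_u/m_u^2)$. Sum over the other colors, divide by $|\Omega|$, and sum over adjacent pairs, using that degrees are at most $k$. □

For the rest of this subsection, assume the hypotheses of Theorem 1.2, with $C$ large in terms of $K$. Since $\sigma\le k$, the slack is then large too. Let
$$W_v=(\ell_v+1-m_v)_+$$
be the shortfall of colors at $v$. The next lemma shows that this shortfall is the whole cost of capping the fugacities.

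LEMMA 3.2. *We have*
$$\sum_c\|Q_cf\|^2+\sum_v\mathbf E\,W_v\gamma_v\ge\frac k{2K\Gamma}\,\mathcal E.$$

PROOF. Hide the color $c$, obtaining $Y=Y_c$ and $I$, and put
$$\Theta_c=\sum_{v\in I}\frac{a_v(c)}{z_v}-\sum_{v:X(v)\ne c}a_v(c),$$
with $a_v(c)$ and $z_v$ evaluated at $X$. Given $X$, the vertices of color $c$ enter $I$ independently, with probabilities $(m_v-1)z_v$. Therefore
$$\mathbf E(\Theta_c\mid X)=Q_cf,\qquad\operatorname{Var}(\Theta_c\mid X)=\sum_{v:X(v)=c}(m_v-1)W_v\,a_v(c)^2.$$
So $\sum_c\mathbf E\Theta_c^2$ is at most the left side of the lemma.

Now condition on $Y$ instead. The vertices with $X(v)\ne c$ and $c\in A(X,v)$ are those $v\in H_Y$ with $N[v]\cap I=\varnothing$. Adding such a vertex to $I$ multiplies the probability by $z_v$ and leaves $a_v(c)$ unchanged. Hence $\mathbf E(\Theta_c\mid Y)=0$, and
$$\mathcal E=\sum_c\mathbf E\bigl[\Theta_c\,(f-\mathbf E(f\mid Y_c))\bigr]\le\Bigl(\sum_c\mathbf E\Theta_c^2\Bigr)^{1/2}\Bigl(\sum_c\mathbf E\operatorname{Var}(f\mid Y_c)\Bigr)^{1/2}.$$
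By Lemma 2.1, the bound $z_v\le1/\ell_v$ and (3),
$$\sum_c\mathbf E\operatorname{Var}(f\mid Y_c)\le\Gamma\sum_v\frac1{\ell_v}\mathbf E\sum_{b\in A(X,v)}\bigl(f(X)-f(X^{v\to b})\bigr)^2\le\frac{2K\Gamma}k\,\mathcal E.$$
Combining the last two displays proves the lemma. □

A shortfall at $v$ is unlikely, but $\gamma_v$ might be concentrated on that event. In that case $\gamma_v$ must be sensitive to the colors of the neighbors, and the terms $\mathcal R_{uv}$ pay for it. This takes the place of a union bound over vertices, which is why no assumption $\Delta=\Omega(\log n)$ is needed.

LEMMA 3.3. *For every vertex $v$,*
$$\mathbf E\,W_v\gamma_v\le\mathbf E\gamma_v+\frac1{96}\sum_{u\in N(v)}\mathcal R_{uv}.$$

PROOF. In case (i) we have $W_v=0$. So assume (ii), and work first in a neighborhood instance, where $m=|L_v\setminus\xi(N(v))|$ and $W=(\ell_v+1-m)_+$.

Recoloring one vertex changes $m$ by at most $1$. Hence $\operatorname{Ent}_ue^{-tm}\le\frac{t^2}8\mathbf Ee^{-tm}$, and Herbst's argument [2, Chapter 6] gives $\mathbf Ee^{-t(m-\mathbf Em)}\le e^{Kkt^2/8}$ for $t>0$. We have $\mathbf Em\ge\ell_v+1+\sigma/(2K)$. With $t=2\sigma/(K^2k)$ it follows that
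$$\mathbf Ee^{tW}\le1+e^{-\sigma^2/(2K^3k)}\le1+1/k.$$
For any function $d$, the variational formula for entropy gives
$$t\,\mathbf E\,Wd^2\le\operatorname{Ent}(d^2)+\mathbf Ed^2\cdot\ln\mathbf Ee^{tW}.$$
The uniform measure on at most $k$ points satisfies $\operatorname{Ent}(d^2)\le(2+\ln k)\operatorname{Var}d$ [14, Theorem A.1]. Applying this to each $\operatorname{Ent}_u(d^2)$, we obtain
$$\mathbf E\,Wd^2\le\frac{K^3k(2+\ln k)}{2\sigma}\sum_u\operatorname{Var}_ud+\frac{K^2}{2\sigma}\mathbf Ed^2\le\frac\sigma{100}\sum_u\operatorname{Var}_ud+\mathbf Ed^2.\tag{5}$$

Return to the full instance. For distinct $b,c\in L_v$, let $\Omega_{bc}$ be the set of colorings $\xi$ of $G-v$ in which $N(v)$ avoids $b$ and $c$. Put $d_{bc}(\xi)=f(\xi^{v\to b})-f(\xi^{v\to c})$. Since $\gamma_v=\frac1{2m_v}\sum_{b,c}d_{bc}^2$, with the sum over ordered pairs of distinct available colors,
$$|\Omega|\,\mathbf E\,W_v\gamma_v=\frac12\sum_{b\ne c}\sum_{\xi\in\Omega_{bc}}W_v\,d_{bc}^2,$$
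and the same identity holds without $W_v$. Within $\Omega_{bc}$, each $u\in N(v)$ always has at least $\sigma-1$ available colors. Hence
$$|\Omega|\,\mathcal R_{uv}\ge2(\sigma-1)\sum_{b\ne c}|\Omega_{bc}|\operatorname{Var}_ud_{bc},$$
where the variance refers to the uniform measure on $\Omega_{bc}$. Given the colors outside $N[v]$, this measure is that of a neighborhood instance at $v$. Apply (5) to $d_{bc}$ and sum. □

PROOF OF THEOREM 1.2. If $m_v\ge\ell_v/2$, then $C_1k^2/m_v^2\le4C_1K^2$. Otherwise
$$C_1k^2/m_v^2\le C_1k^2/\sigma^2\le k/(2K)\le W_v.$$
So Lemmas 3.1 and 3.2 give
$$\|\mathcal Lf\|^2\ge\Bigl(\frac k{2K\Gamma}-4C_1K^2\Bigr)\mathcal E+\sum_v\Bigl(\frac1{48}\sum_{u\in N(v)}\mathcal R_{uv}-2\,\mathbf E\,W_v\gamma_v\Bigr).$$
By Lemma 3.3, the last sum is at least $-2\mathcal E$. Since $\Gamma\le k/C$, we conclude that $\|\mathcal Lf\|^2\ge k\mathcal E/(4K\Gamma)$. Now apply Theorem 1.1. □

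3.2. *From spectral gaps to entropy.* Assume the hypotheses of Theorem 1.3. In this subsection $C$ denotes constants that depend only on $K$. We write $\mathrm D(\nu\|\pi)$ for relative entropy, $\nu_v$ for a marginal, and $\nu^\tau$ for $\nu$ conditioned on a partial coloring $\tau$.

Given all other colors, a vertex takes a specified color with probability at most $1/\sigma$. So in the instance and in each of its pinnings,
$$\pi(c\notin X(B))\ge(1-1/\sigma)^k\ge4^{-K}\quad(|B|\le k),\qquad\frac{4^{-K}}k\le\pi_v(c)\le\frac Kk\quad(c\in L_v).\tag{6}$$

The following concentration bound is proved by a martingale argument in the style of Chen and Eldan [8].

LEMMA 3.4. *Let $w_v:[k]\to[0,1]$. Suppose that $|g(X)-g(X')|\le w_v(X(v))+w_v(X'(v))$ whenever $X,X'\in\Omega$ differ only at $v$. Then for every distribution $\nu$ on $\Omega$,*
$$\nu g-\pi g\le\mathrm D(\nu\|\pi)+\frac Ck\sum_{v,c}w_v(c)^2.$$
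*The same holds in every pinning.*

PROOF. The quantity $\nu g-\mathrm D(\nu\|\pi)$ is maximized by $\nu\propto e^g\pi$, so assume that $\nu$ has this form. Draw $X$ from $\nu$ and reveal its colors in uniformly random order. If $\tau$ denotes the revealed part, then $\pi^\tau g$ moves from $\pi g$ to $g(X)$.

Let $R$ be the set of unrevealed vertices, and put $\varphi_v=\nu^\tau_v/\pi^\tau_v$. The expected next increment of $\pi^\tau g$ is
$$\frac1{|R|}\operatorname{Cov}_{\pi^\tau}\Bigl(g,\ \sum_{v\in R}\varphi_v(X(v))\Bigr).$$
We have $\nu_v^\tau(c)\le e^2/\sigma$, so $\varphi_v\le C$ by (6). This implies $\operatorname{Var}_{\pi^\tau}\varphi_v\le C\,\mathrm D(\nu^\tau_v\|\pi^\tau_v)$. Put $s_v=k^{-1}\sum_cw_v(c)^2$, so that $\operatorname{Var}_vg\le2Ks_v$ under $\pi^\tau$. Apply Cauchy–Schwarz, and then the Poincaré inequality for $\pi^\tau$ to both functions. The expected increment is at most
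$$C\Bigl(\frac1{|R|}\sum_{v\in R}s_v\Bigr)^{1/2}\Bigl(\frac1{|R|}\sum_{v\in R}\mathrm D(\nu_v^\tau\|\pi_v^\tau)\Bigr)^{1/2}.$$
Summed over all steps, the two averages have expectations $\sum_vs_v$ and, by the chain rule, $\mathrm D(\nu\|\pi)$. Hence $\nu g-\pi g\le C(\mathrm D(\nu\|\pi)\sum_vs_v)^{1/2}$, which implies the claim. □

PROOF OF THEOREM 1.3. We may assume that $f>0$ and that $\nu=f\pi$ is a probability distribution. Write $\operatorname{Ent}_S$ for $\operatorname{Ent}_Sf$, and let $J=\sum_v\operatorname{Ent}_v$. If $\tau$ is the coloring outside $S$, drawn from $\nu$, then $\operatorname{Ent}_S=\mathbf E\,\mathrm D(\nu^\tau\|\pi^\tau)$. For $v\in S$ put
$$h_v(S)=\mathbf E\sum_c\Bigl(\sqrt{\nu_v^\tau(c)}-\sqrt{\pi_v^\tau(c)}\Bigr)^2.$$
We prove three inequalities:
$$\operatorname{Ent}_S-\operatorname{Ent}_{S-v}\le C\bigl(h_v(S)+\operatorname{Ent}_v\bigr),\tag{7}$$
$$\sum_{v\in S}h_v(S)\le C\operatorname{Ent}_S,\tag{8}$$
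$$\sum_{v\notin S}h_v(S+v)\le C(\operatorname{Ent}_S+J).\tag{9}$$

*Proof of* (7). The left side is $\mathbf E\,\mathrm D(\nu^\tau_v\|\pi^\tau_v)$. Let $\tilde\nu_v$ be the marginal at $v$ after a heat-bath update of $v$ is applied to $\nu^\tau$. By data processing, $\mathbf E\,\mathrm D(\nu_v^\tau\|\tilde\nu_v)\le\operatorname{Ent}_v$. By (6), $\tilde\nu_v\le M\pi^\tau_v$ with $M=K4^K$.

Let $\chi(x,y)=x\ln(x/y)-x+y$, and let $\tilde y\le My$. If $x\le e^2M^2y$, then
$$\chi(x,y)\le(x-y)^2/y\le C(\sqrt x-\sqrt y)^2.$$
Otherwise $\chi(x,\tilde y)\ge\frac12x\ln(x/y)\ge\frac12\chi(x,y)$. Summing over colors gives (7).

*Proof of* (8). Fix $\tau$. Put $\theta_v=(\nu_v^\tau-\pi_v^\tau)/(\nu_v^\tau+\pi_v^\tau)$ on the remaining list of $v$, and $\theta_v=0$ elsewhere. Let $\Sigma=\sum_{v,c}(\nu_v^\tau+\pi_v^\tau)(c)\,\theta_v(c)^2$. Apply Lemma 3.4 to $g=\eta\sum_v\theta_v(X(v))$, where $0<\eta\le1$. With (6), this gives
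$$\eta\Sigma\le\mathrm D(\nu^\tau\|\pi^\tau)+C\eta^2\Sigma.$$
Take $\eta$ to be a small constant, and use $(\sqrt x-\sqrt y)^2\le(x-y)^2/(x+y)$.

*Proof of* (9). For $v\notin S$, let $F_{v,c}$ be the indicator of $c\notin X(N(v))$, and put $\beta^\tau_{v,c}=\nu^\tau F_{v,c}-\pi^\tau F_{v,c}$. Apply Lemma 3.4 with
$$g=\frac\eta k\sum_{v\notin S,\,c}\beta^\tau_{v,c}F_{v,c},\qquad w_u(c)=\frac\eta k\sum_{v\in N(u)\setminus S}|\beta^\tau_{v,c}|.$$
Since degrees are at most $k$, we have $w_u\le\eta$ and $\sum w_u(c)^2\le\eta^2\sum(\beta^\tau_{v,c})^2$. For a small constant $\eta$ we obtain
$$\frac1k\sum_{v\notin S,\,c}(\beta^\tau_{v,c})^2\le C\,\mathrm D(\nu^\tau\|\pi^\tau).\tag{10}$$

Now fix $v\notin S$ and write $\tau=(\tau',b)$, where $b$ is the color of $v$. For $b,c$ in the list left at $v$ by $\tau'$, put
$$q_\nu(b,c)=\nu^{\tau'}\bigl(X(v)=b,\ c\in A(X,v)\bigr).$$
Define $q_\pi$ in the same way; it is symmetric. Let $\varphi=\nu_v^{\tau'}/\pi_v^{\tau'}$. Since $\pi^\tau F_{v,c}\ge4^{-K}$,
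$$\Bigl(\sqrt{q_\nu(b,c)}-\sqrt{\varphi(b)q_\pi(b,c)}\Bigr)^2\le4^K\nu_v^{\tau'}(b)\,(\beta^\tau_{v,c})^2.$$
Recoloring $v$ matches the colorings counted by $q_\nu(b,c)$ with those counted by $q_\nu(c,b)$. So the triangle inequality in $\ell^2$ gives, on averaging over $\tau'$,
$$\mathbf E\sum_{b,c}\Bigl(\sqrt{q_\nu(b,c)}-\sqrt{q_\nu(c,b)}\Bigr)^2\le2k\operatorname{Var}_v\sqrt f\le2k\operatorname{Ent}_v.$$
The last two displays and the symmetry of $q_\pi$ yield
$$\frac1k\,\mathbf E\sum_{b,c}q_\pi(b,c)\bigl(\sqrt{\varphi(b)}-\sqrt{\varphi(c)}\bigr)^2\le C\operatorname{Ent}_v+\frac Ck\,\mathbf E\sum_c(\beta^\tau_{v,c})^2.$$
By (6), $q_\pi(b,c)/k\ge\pi_v^{\tau'}(b)\pi_v^{\tau'}(c)/M$. Put $r=\sum_c\pi_v^{\tau'}(c)\sqrt{\varphi(c)}\le1$. The left side is then at least $\mathbf E(2-2r^2)/M\ge\mathbf E(2-2r)/M=h_v(S+v)/M$. Summing over $v$ and using (10) proves (9).

To finish, let $\Phi_j$ be the average of $\operatorname{Ent}_S$ over the sets of size $j$, and let $n=|V|$. By (7) and (8), and by (7) and (9), respectively,
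$$(j+1)(\Phi_{j+1}-\Phi_j)\le C(\Phi_{j+1}+J),\qquad(n-j)(\Phi_{j+1}-\Phi_j)\le C(\Phi_j+J).$$
Adding these gives $(1-C_2/n)(\Phi_{j+1}+J)\le\Phi_j+J$, where $C_2$ depends only on $K$. We may assume $n\ge2C_2$, because adding isolated vertices with list $[k]$ preserves the hypotheses. Since $\Phi_0=0$, we get $\operatorname{Ent}f=\Phi_n\le4^{C_2}J$. □

**4. Independent sets.**

4.1. *Poincaré inequalities.* Fix fugacities $z$ and numbers $a_v\in[-1,1]$. For $H\subseteq V$, consider the hard-core model on $G[H]$. Let $Z(H)$ be its partition function, $p_v(H)$ the probability that $v\in I$, and $M(H)$ the expectation of $\sum_{v\in I}a_v$. Put
$$D(H,B)=M(H)-M(H\setminus B),\qquad s(H,B)=\ln\frac{Z(H)}{Z(H\setminus B)},$$
and, for $v\in H$, put $\phi_v(H)=a_v-D(H-v,N(v))$. Conditioning on whether $v\in I$ gives
$$D(H,\{v\})=p_v(H)\phi_v(H),\qquad p_v(H)\le s(H,\{v\}),\qquad p_v(H)\le z_ve^{-s(H-v,N(v))}.\tag{11}$$
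Following Weitz [25], delete the vertices $u_1,u_2,\ldots$ of $B\cap H$ one at a time, and let $H_i$ be the set just before $u_i$ is deleted. Then
$$D(H,B)=\sum_ip_{u_i}(H_i)\phi_{u_i}(H_i),\qquad\sum_ip_{u_i}(H_i)\le s(H,B).\tag{12}$$

Let $\Psi(t)$ be the supremum of $|p_v(H)\phi_v(H)|$ over all $z\le t\lambda$ and all $a,H,v$. By (11) and (12),
$$|\phi_v(H)|\le1+|N(v)\cap H|\,\Psi(t),\qquad\Psi(t)\le t\,(1+\Delta\Psi(t))\max_v\lambda_v.\tag{13}$$

The next lemma is the field dynamics argument of [6, 8].

LEMMA 4.1. *We have $\Gamma(G,\lambda)\le\exp\int_0^1\Delta\Psi(t)\,dt/t$.*

PROOF. Let $z\le\lambda$. Give the vertices independent uniform labels in $[0,1]$, and let $I_t$ be the set of vertices of $I$ with label above $t$. Given $I_t$, the set $I\setminus I_t$ follows the hard-core model with fugacities $tz$ outside $N[I_t]$. Let $p_v$ denote its marginals.

In this model $\operatorname{Cov}(\mathbf 1_{v\in I},\sum_{u\in I}a_u)=p_v(1-p_v)\phi_v$. By (13), row $v$ of the covariance matrix therefore has absolute sum at most $(1+\Delta\Psi(t))p_v$. Hence that matrix is at most $(1+\Delta\Psi(t))\operatorname{diag}(p)$ in the semidefinite order. By Cauchy–Schwarz,
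$$\sum_{v:p_v>0}\frac{\operatorname{Cov}(F,\mathbf 1_{v\in I}\mid I_t)^2}{p_v}\le(1+\Delta\Psi(t))\operatorname{Var}(F\mid I_t).$$

As $t$ decreases, $\mathbf E(F\mid I_t)$ is a martingale. The vertex $v$ joins $I_t$ at rate $p_v/t$, causing a jump of size $\operatorname{Cov}(F,\mathbf 1_{v\in I}\mid I_t)/p_v$. So $\mathcal V(t)=\mathbf E\operatorname{Var}(F\mid I_t)$ satisfies
$$t\,\mathcal V'(t)\le(1+\Delta\Psi(t))\mathcal V(t).$$
Now $\mathcal V(1)=\operatorname{Var}F$, and $\mathcal V(t)/t\to\mathbf E\sum_{v\in I}(F(I)-F(I-v))^2$ as $t\to0$. Integrating proves the lemma. □

Case (c) needs a refinement of (12). After stepping from $v$ to a neighbor $u$, we discard all their common neighbors.

LEMMA 4.2. *Let $z\le\lambda$, and suppose that $\Psi=\Psi(1)\ge1/\omega$. Fix $v$ and put $d_u=\omega+|N(u)\setminus N[v]|$. Then for all $\theta>0$ and all $H\subseteq V-v$,*
$$|D(H,N(v))|\le\Psi\Bigl(\theta\,s(H,N(v))+\sum_{u\in N(v)\cap H}(1-\theta/d_u)_+\Bigr).$$

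PROOF. We use induction on $|N(v)\cap H|$, the empty case being trivial. Pick $u\in N(v)\cap H$, and put
$$H_0=H\setminus(N(v)\cap N[u]),\qquad p=p_u(H),\qquad\phi=\phi_u(H_0+u).$$
Then $\phi+M(H_0)=a_u+M(H\setminus N[u])$. Conditioning on whether $u\in I$ gives
$$D(H,N(v))=(1-p)D(H-u,N(v))+pD(H_0,N(v))+p\phi.$$

We have $p\le p_u(H_0+u)$, so $|p\phi|\le\Psi$. The neighbors of $u$ in $H_0$ lie outside $N[v]$, so (13) gives $|\phi|\le d_u\Psi$. Consequently
$$|p\phi|\le\Psi\min\{1,pd_u\}\le\Psi\bigl(\theta p+(1-\theta/d_u)_+\bigr).$$
Apply the inductive hypothesis to $H-u$ and $H_0$, noting that
$$s(H_0,N(v))\le s(H-u,N(v))\le s(H,N(v))-p.\qquad\square$$

PROOF OF THEOREM 1.7. By Lemma 4.1 and (13),
$$\Gamma(G,\lambda)\le\exp\bigl(K(1+\Delta\Psi(1))\bigr).$$
So in cases (a)–(c) it suffices to bound $\Delta\Psi(1)$. Below we write $s=s(H-v,N(v))$, and we use the inequality
$$e^{-s}(\theta s+\alpha)\le\theta e^{\alpha/\theta-1}\qquad(\theta>0).\tag{14}$$

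(a) Here $|M(H)|\le\sum_v\lambda_v\le K$. Hence $|\phi_v|\le1+2K$ and $\Delta\Psi(1)\le K(1+2K)$.

(b) We use a square-root potential, as in [23]. Let $\Xi$ be the supremum of $\sqrt{p_v(H)}\,|\phi_v(H)|$. By (12) and Cauchy–Schwarz, $|\phi_v(H)|\le1+\Xi\sqrt{s\deg(v)}$. By (11) and $se^{-s}\le1/e$,
$$\Xi\le\sqrt{K/\Delta}+\sqrt{1-\varepsilon}\;\Xi.$$
Hence $\Psi(1)\le\sqrt{K/\Delta}\,\Xi\le2K/(\varepsilon\Delta)$.

(c) Suppose that $\Psi=\Psi(1)\ge1/\omega$. Fix $v$, and order its neighbors so that $d_{u_1}\ge d_{u_2}\ge\cdots$. Let $j$ be the largest index with $d_{u_j}\ge\omega+j$, or $0$ if there is none. Put $U=\{u_1,\ldots,u_j\}$ and $\theta=\omega+j$. By integrality, $d_u\ge\theta$ on $U$ and $d_u\le\theta$ off $U$. Now (11), Lemma 4.2 and (14) give
$$|p_v(H)\phi_v(H)|\le\Psi\lambda_ve^{-s}\Bigl(\omega+\theta s+\sum_{u\in U}\bigl(1-\tfrac\theta{d_u}\bigr)\Bigr)\le\Psi\lambda_v(\omega+|U|)\exp\Bigl(-\sum_{u\in U}\frac1{d_u}\Bigr).$$
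The right side takes finitely many values, all less than $\Psi$. This contradicts the definition of $\Psi$, so $\Psi<1/\omega\le1/(\varepsilon\Delta)$.

(d) Put $x=\Delta\Psi(t)$. By (12) and (13), $|\phi_v(H)|\le1+s(1+x)$. So (11) and (14) give
$$x\le te^{-\varepsilon}(1+x)e^{1/(1+x)}.$$
Dividing by $x$ and taking logarithms, we get $x\le2/(\varepsilon+\ln(1/t))$. The range $t\ge1/e$ therefore contributes at most $2\ln(1+1/\varepsilon)$ to the integral in Lemma 4.1. For $t\le1/e$ we have $x\le2$, hence $x\le3et$ by (13), and this range contributes at most $3$. □

4.2. *Proof of Theorem* 1.8. Discard the vertices of fugacity zero. Write $p_u=\mathbf{Pr}(u\in I)$ and $y_u=z_u(\deg(u)+1)$. We need a lower bound on variances.

LEMMA 4.3. *For all real numbers $b_u$,*
$$\operatorname{Var}\Bigl(\sum_{u\in I}b_u\Bigr)\ge\sum_u\frac{p_ub_u^2}{1+y_u}.$$

PROOF. Let $\chi_u$ be the indicator of $I\cap N[u]=\varnothing$. Put $a_u=b_u/(1+y_u)$ and
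$$\Theta=\sum_ua_u(\mathbf 1_{u\in I}-z_u\chi_u).$$
For every $F$ we have $\mathbf E[z_u\chi_uF(I)]=\mathbf E[\mathbf 1_{u\in I}F(I-u)]$, and so
$$\mathbf E\,\Theta F=\mathbf E\sum_{u\in I}a_u\bigl(F(I)-F(I-u)\bigr).$$
Let $\Sigma$ be the right side of the lemma. Then $\mathbf E\Theta=0$ and $\mathbf E[\Theta\sum_{u\in I}b_u]=\Sigma$. Taking $F=\Theta$ gives
$$\mathbf E\Theta^2=\sum_up_ua_u^2+\sum_u\sum_{w\in N[u]}\mathbf E\bigl[(a_uz_u\chi_u)(a_wz_w\chi_w)\bigr]\le\sum_up_ua_u^2(1+y_u)=\Sigma.$$
Here we used $2\alpha\beta\le\alpha^2+\beta^2$ and $z_u\mathbf E\chi_u=p_u$. Cauchy–Schwarz completes the proof. □

PROOF OF THEOREM 1.8. For $t\le0$, let the fugacities evolve by $\dot z_u=z_u\psi(y_u)$, reaching their given values at $t=0$. Since $\psi\ge1$, they tend to $0$ as $t\to-\infty$. Write $\psi_u=\psi(y_u)$. By Lemma 4.3,
$$\begin{aligned}\frac d{dt}\Bigl(\sum_up_u\psi_u-\ln Z\Bigr)&=\operatorname{Var}\Bigl(\sum_{u\in I}\psi_u\Bigr)+\sum_up_u\psi_u\bigl(y_u\psi'(y_u)-1\bigr)\\&\ge\sum_up_u\psi_u\Bigl(\frac{\psi_u}{1+y_u}+y_u\psi'(y_u)-1\Bigr)=0,\end{aligned}$$
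because $y\psi'(y)=1-\ln(1+y)/y$. The differentiated quantity tends to $0$ as $t\to-\infty$, so it is nonnegative at $t=0$. □
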